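\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[body={15cm,21.5cm},centering]{geometry}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\bb}{\mathsf{b}}

\title[Isometric immersions below the exponent $2/3$]{Smoothness and rigidity of codimension one isometric immersions below the H\"older exponent $2/3$}
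\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if $n\geq4$ is even and the Pfaffian form of a smooth $n$-dimensional Riemannian manifold vanishes nowhere, then every $C^{1,\alpha}$ isometric immersion into $\R^{n+1}$ with $\alpha>\frac12+\frac1{n+2}$ is smooth. In particular it is rigid, and for compact manifolds it is convex and of bounded extrinsic curvature. Previously, bounded extrinsic curvature was known for positive Pfaffian and $\alpha>n/(n+1)$. For metrics of hypersurfaces with definite second fundamental form we obtain rigidity for $\alpha>\frac12+\frac1{2n+2}$, which is $\alpha>3/5$ for the round $S^4$. We also show that the integral identity relating the Pfaffian to the Brouwer degree of the Gauss map holds for $\alpha>2/3$, for every smooth metric in every even dimension.
\end{abstract}
\maketitle

\section{Introduction}

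\subsection{Statement of results}
Let $(M,g)$ be a smooth, connected, oriented Riemannian manifold of dimension $n$. It has no boundary and need not be complete. A positively oriented local orthonormal frame $X_1,\dots,X_n$ has dual forms $\theta^i$, connection forms $\omega_{ij}=-\omega_{ji}$ and curvature forms $\Omega_{ij}$, which satisfy
\begin{equation}\label{eq:cartan}
d\theta^i=-\sum_j\omega_{ij}\wedge\theta^j,\qquad
\Omega_{ij}=d\omega_{ij}+\sum_l\omega_{il}\wedge\omega_{lj}.
\end{equation}
For even $n$ and a skew matrix $G$ of two-forms we put
\[
\Pf(G)=\frac1{n!}\sum_{\zeta\in\mathrm{Sym}(n)}\sgn\zeta\;G_{\zeta(1)\zeta(2)}\wedge\dots\wedge G_{\zeta(n-1)\zeta(n)},
\]
and we write $\Pf(\Omega)=K\,\theta^1\wedge\dots\wedge\theta^n$. With this normalization, $K$ is the Jacobian of the normal $\nu:M\to S^n$ of any smooth isometric immersion into $\R^{n+1}$.

Behr and Olbermann \cite{BO} showed that an integrated form of this fact holds for $C^{1,\alpha}$ immersions with $\alpha>n/(n+1)$. Our first result makes the exponent independent of the dimension.

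\begin{theorem}\label{thm:degree}
Let $n$ be even, $U\subset\R^n$ open and bounded, and $\alpha>2/3$. Let $y\in C^1(\overline U;\R^{n+1})\cap C^{1,\alpha}_\loc(U;\R^{n+1})$ be an immersion of $\overline U$ whose metric $g=Dy^TDy$ is smooth in $U$. Then
\[
\int_U\varphi\circ\nu\,\Pf(\Omega)=\int_{S^n}\varphi(z)\deg(\nu,U,z)\,d\HH^n(z)
\]
for every bounded Borel function $\varphi$ with compact support in $S^n\setminus\nu(\partial U)$.
\end{theorem}

The main application of this identity in \cite{BO} concerns the following notion, due to Pogorelov \cite{Po}.

\begin{definition}
The \emph{extrinsic curvature} of a $C^1$ immersion $y:M\to\R^{n+1}$ is the supremum of $\sum_i\HH^n(\nu(E_i))$ over all finite families of disjoint closed sets $E_i\subset M$.
\end{definition}

It is proved in \cite{BO} that the extrinsic curvature is finite if $M$ is compact, $K>0$ and $\alpha>n/(n+1)$. We obtain a stronger conclusion from an exponent that decreases with the dimension. Set
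\[
\alpha_k=\frac{k+1}{2k+1}=\frac12+\frac1{4k+2},
\]
so that $\alpha_1=2/3$, $\alpha_2=3/5$, $\alpha_3=4/7$, and so on.

\begin{theorem}\label{thm:pf}
Let $n\geq4$ be even, and suppose that $K$ vanishes nowhere on $M$. Let $k=\lfloor(n+2)/4\rfloor$ and $\alpha>\alpha_k$. Then every isometric immersion $y\in C^{1,\alpha}_\loc(M;\R^{n+1})$ is of class $C^\infty$.

The extrinsic curvature of $y$ is at most $\int_M|K|\,d\vol_g$, and $y$ is unique up to an isometry of $\R^{n+1}$. If $M$ is compact, then $y$ is an embedding onto the boundary of a convex body.
\end{theorem}

Here $\alpha_k\leq\frac12+\frac1{n+2}$. Thus every fixed $\alpha>1/2$ is admissible in all sufficiently large even dimensions. For the metrics of convex hypersurfaces the exponent can be lowered further, and the parity of $n$ plays no role.

\begin{theorem}\label{thm:convex}
Let $n\geq3$ and let $y\in C^{1,\alpha}_\loc(M;\R^{n+1})$ be an isometric immersion. Suppose that one of the following holds:
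\begin{enumerate}[(i)]
\item $(M,g)$ has a smooth isometric immersion into $\R^{n+1}$ with definite second fundamental form, and $\alpha>\alpha_{\lfloor n/2\rfloor}$;
\item $(M,g)$ has positive sectional curvature, and $\alpha>2/3$ if $n=3$, or $\alpha>3/5$ if $n\geq4$.
\end{enumerate}
Then $y$ is of class $C^\infty$ and unique up to an isometry of $\R^{n+1}$.
\end{theorem}

For example, if $\alpha>3/5$, then every $C^{1,\alpha}$ isometric immersion into $\R^5$ of a connected open subset of the round $S^4$ is standard. The thresholds compare as follows.
\[
\begin{array}{l|ccccc}
n&4&6&8&10&n\to\infty\\\hline
\text{Behr--Olbermann}&4/5&6/7&8/9&10/11&1\\
\text{Theorem \ref{thm:pf}}&2/3&3/5&3/5&4/7&1/2\\
\text{Theorem \ref{thm:convex}(i)}&3/5&4/7&5/9&6/11&1/2
\end{array}
\]
Smoothness requires some assumption on the curvature, as cylinders over $C^{1,\alpha}$ curves show.

\subsection{Scientific context}
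By the theorem of Nash and Kuiper \cite{Na,Ku}, short immersions in codimension one can be uniformly approximated by isometric immersions of class $C^1$. This flexibility persists in $C^{1,\alpha}$ for small $\alpha$. The best ranges known to us are $\alpha<1/3$ for $n=2$, due to Cao, Hirsch and Inauen \cite{CHI}, and $\alpha<1/(2n-1)$ in general, due to Inauen \cite{In}.

In the opposite direction, Borisov \cite{Bo} proved that closed surfaces of positive curvature are rigid for $\alpha>2/3$. Conti, De Lellis and Sz\'ekelyhidi \cite{CDS} derived this from the case $n=2$ of Theorem \ref{thm:degree}. De Lellis and Pakzad \cite{DP} treated flat metrics, using a distributional second fundamental form, and Pakzad \cite{Pa} treated nonnegative curvature. Newell and Nguyen \cite{NN} recently reached the class $C^1\cap W^{1+2/3,3}$. All of these results concern surfaces.

For $n>2$, the closest earlier work is \cite{BO}, which leaves rigidity open. The exponent $n/(n+1)$ also appears in the strong chain rule for Jacobians of Gladbach and Olbermann \cite{GO}. To our knowledge, rigidity of $C^{1,\alpha}$ isometric immersions of the round sphere $S^n$ into $\R^{n+1}$ has not previously been established with $\alpha<2/3$ in any dimension.

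A much discussed candidate for the critical exponent is $1/2$; see \cite{Gr2,DI} and the introduction of \cite{In}. The statement one would most like to have is therefore rigidity for all $\alpha>1/2$ in each fixed dimension. We do not prove this. Our thresholds reach $1/2$ only in the limit $n\to\infty$, we do not claim that they are sharp, and we obtain nothing new for $n=2$.

We now describe the method. After mollification at scale $\e$, the second fundamental form $h$ is $O(\e^{\alpha-1})$, and the error $\tau$ in the connection is $O(\e^{2\alpha-1})$. The exponent $2/3$ is the point at which $h\tau\to0$. Below $2/3$, we show that suitable products $h\tau^r$ still have distributional limits $\Xi^r$, and that the curvature tensor couples them in a linear system. Since $h\tau^k\to0$ for $\alpha>\alpha_k$, the system terminates. Its last unknown satisfies an elliptic system and is therefore continuous. Where it is nonzero, it serves as the coefficient of an elliptic equation for $y$, and this forces it to vanish after all. The $\Xi^r$ are thus removed one at a time, until only $\Xi^0=h$ is left.

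Several ingredients come from elsewhere. The estimate for $\tau$ is from \cite{CDS}; see also \cite{DI}. Treating the mollification parameter as an additional variable is a standard device for weak Jacobians \cite{BN,GO}. Computing with connection and curvature forms on a bundle of tangent vectors goes back to Chern \cite{Ch}, and the algebra we use is that of double forms \cite{Kul}. The idea that each factor of a small one-form improves the admissible H\"older exponent comes from Gromov's work on Carnot groups \cite{Gr1}; see also \cite{BKP}. For the role of $2/3$ in that setting, see \cite{Zu,WY}.

\subsection{Plan of the paper}
Section \ref{sec:lit} collects facts on H\"older spaces, elliptic systems, smooth hypersurfaces and mollification. In Section \ref{sec:forms} we construct the distributions $\Xi^r$, prove a regularity criterion, and verify it under our curvature assumptions. That section ends with an estimate for Jacobians, which is needed only for Theorem \ref{thm:degree}. The theorems are deduced in Section \ref{sec:proofs}.

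\subsection{Notation}
We assume $1/2<\alpha<1$, which is no loss of generality. We work in an oriented chart $U\subset\R^n$, and $X_1,\dots,X_n$ is obtained from $\partial_1,\dots,\partial_n$ by the Gram--Schmidt process for $g$. The normal is chosen so that $(\nu,\partial_1y,\dots,\partial_ny)$ is positively oriented.

We fix a standard mollifier $\rho$ supported in the unit ball, and write $\psi_\e=\e^{-n}\psi(\cdot/\e)$ for any kernel $\psi$. Estimates are meant on compact subsets of $U$ and for small $\e$, with constants independent of $\e$. The symbol $\CC^s$ denotes the local H\"older--Zygmund space $B^s_{\infty,\infty,\loc}$, which equals $C^{0,s}_\loc$ for $0<s<1$. Wedge signs are often omitted.

\section{Results from the literature}\label{sec:lit}

\subsection{H\"older spaces and products}
We use three standard consequences of Littlewood--Paley theory; see \cite[Chapter 2]{BCD}.
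\begin{enumerate}[(H1)]
\item A bounded family in $\CC^s$ that converges in the sense of distributions converges in $\CC^{s'}$ for all $s'<s$.
\item A family of distributions is bounded in $\CC^{\alpha-1}$ if, locally and for every small $\delta>0$, each member can be written as $f_0+\sum_j\partial_jf_j$ with $|f_0|\leq C\delta^{\alpha-1}$ and $|f_j|\leq C\delta^\alpha$.
\item For $1/2<\beta<1$, multiplication extends to a continuous bilinear map $\CC^\beta\times\CC^{\beta-1}\to\CC^{\beta-1}$.
\end{enumerate}
The product in (H3) is the limit of the products of the mollified factors. Hence it commutes with multiplication by smooth functions, and the Leibniz rule holds for two functions in $\CC^\beta$.

For $A,w\in\CC^\alpha$ we have
\begin{equation}\label{eq:comm}
\big|(A\,\partial_jw)*\rho_\e-A\,\partial_j(w*\rho_\e)\big|\leq C\e^{2\alpha-1}.
\end{equation}
This follows by applying (H3) to $A(x+\e\,\cdot)-A(x)$ and $w(x+\e\,\cdot)-w(x)$, whose $C^{0,\alpha}$ norms on the ball of radius $2$ are $O(\e^\alpha)$.

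\subsection{Overdetermined elliptic systems}

\begin{lemma}\label{lem:ell}
\begin{enumerate}[(i)]
\item Let $\mathcal P$ be a linear first order system with smooth coefficients whose principal symbol is injective at every nonzero covector. If $w$ is a distribution with $\mathcal Pw\in\CC^s$, then $w\in\CC^{s+1}$.
\item Let $A^{pq}$ be continuous functions with values in a finite-dimensional space, and suppose that $\sum A^{pq}(x_0)\xi_p\xi_q\neq0$ for all $\xi\in\R^n\setminus\{0\}$. Then there are balls $B\subset B'$ centered at $x_0$ such that all smooth scalar functions $w$ satisfy
\[
\|D^2w\|_{L^2(B)}\leq C\Big\|\sum A^{pq}\partial_p\partial_qw\Big\|_{L^2(B')}+C\|w\|_{H^1(B')}.
\]
\end{enumerate}
\end{lemma}

Part (i) is interior regularity for the elliptic operator $\mathcal P^*\mathcal P$; see \cite[Chapter 13, \S8]{Ta}. For (ii), one applies Plancherel's theorem to a cutoff of $w$, with the coefficients frozen at $x_0$, and absorbs the error.

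\subsection{Smooth hypersurfaces}\label{sec:classical}
We need two classical theorems \cite[Chapter VII, \S\S5--6]{KN}. Let $y:M\to\R^{n+1}$ be a smooth isometric immersion. The Beez--Killing theorem says that if its second fundamental form has rank at least three everywhere, then every smooth isometric immersion of $M$ into $\R^{n+1}$ is congruent to $y$. Hadamard's theorem says that if $M$ is compact, $n\geq2$, and the second fundamental form is everywhere nondegenerate, then $y$ embeds $M$ as the boundary of a convex body.

\subsection{Mollified immersions and their frames}
Let $y\in C^{1,\alpha}_\loc(U;\R^{n+1})$ induce the smooth metric $g$. Put $e_j=dy(X_j)$, $y_\e=y*\rho_\e$ and $g_\e=Dy_\e^TDy_\e$. Let $e^\e_j$, $\nu_\e$, $\theta^i_\e$ and $\omega^\e_{ij}$ be the corresponding objects for $y_\e$ and $g_\e$. The vectors $e_j^\e$ and $\nu_\e$ are smooth functions of $Dy_\e$, so they converge to $e_j$ and $\nu$ in $\CC^\beta$ for every $\beta<\alpha$.

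We define one-forms $\tau_{ij}=\omega^\e_{ij}-\omega_{ij}$ and $h_j=\langle de^\e_j,\nu_\e\rangle$, suppressing their dependence on $\e$. Then
\begin{equation}\label{eq:frame}
de^\e_j=\sum_i(\omega_{ij}+\tau_{ij})e^\e_i+h_j\nu_\e,\qquad d\nu_\e=-\sum_jh_je_j^\e .
\end{equation}
The following is a small extension of \cite[Proposition 1]{CDS}.

\begin{lemma}\label{lem:moll}
We have
\begin{gather*}
|\theta^i_\e-\theta^i|\leq C\e^\alpha,\qquad|\tau_{ij}|\leq C\e^{2\alpha-1},\qquad|h_j|\leq C|D^2y_\e|\leq C\e^{\alpha-1},\\
|\partial_\e e^\e_j|\leq C\e^{\alpha-1},\qquad|\langle\partial_\e e^\e_j,e^\e_i\rangle|\leq C.
\end{gather*}
\end{lemma}

\begin{proof}
Only the second and the last estimate need an argument. Put $f_i=\partial_iy$, fix $x$, and let $c_i=\partial_iy_\e(x)$. For a smooth kernel $\psi$ supported in the unit ball, set
\[
b_{lij}=\langle\partial_l(f_i*\psi_\e)(x),c_j\rangle .
\]
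This is symmetric in $l$ and $i$. For $|z-x|\leq\e$ we have
\[
g_{ij}(z)=\langle f_i(z),c_j\rangle+\langle c_i,f_j(z)\rangle-\langle c_i,c_j\rangle+O(\e^{2\alpha}).
\]
Convolution with $\partial_l(\psi_\e)$ gives
\[
b_{lij}+b_{lji}=(\partial_lg_{ij}*\psi_\e)(x)+O(\e^{2\alpha-1}).
\]
For $\psi=\rho$ the left hand side is $\partial_l(g_\e)_{ij}(x)$. Hence $g_\e-g=O(\e^{2\alpha-1})$ in $C^1$. The connection forms are smooth functions of the metric and its first derivatives, so the bound on $\tau$ follows.

For general $\psi$, the identity
\[
2b_{lij}=(b_{lij}+b_{lji})+(b_{ilj}+b_{ijl})-(b_{jli}+b_{jil})
\]
shows that $b_{lij}$ is bounded. Now $\partial_\e(f_i*\rho_\e)=\sum_l\partial_l(f_i*\psi^l_\e)$ with $\psi^l(z)=-z_l\rho(z)$. Therefore $\langle\partial_\e\partial_iy_\e,\partial_jy_\e\rangle$ is bounded, and so is $\partial_\e g_\e$. Each $e^\e_j$ is a linear combination of the $\partial_iy_\e$ with coefficients that are smooth functions of $g_\e$. This gives the last estimate.
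\end{proof}

\section{Distributional curvature forms and their vanishing}\label{sec:forms}

\subsection{Forms on the tangent bundle}
Let $\A$ be the real algebra generated by commuting variables $a_1,\dots,a_n$ and anticommuting variables $\theta^1,\dots,\theta^n,\eta^1,\dots,\eta^n$. We think of $a$ as a tangent vector, and of the $\theta^i$ and $\eta^i$ as two copies of the dual basis. The left derivatives $\partial_{\theta^i}$ and $\partial_{\eta^i}$ are odd derivations, and so are
\[
\iota=\sum_ia_i\partial_{\eta^i},\qquad\sd=\sum_i\theta^i\partial_{a_i},\qquad\sd'=\sum_i\eta^i\partial_{a_i}.
\]
These three operators do not depend on the choice of basis. The curvature tensor gives the $\A$-valued functions
\[
R=\frac12\sum_{i,j}\Omega_{ij}\eta^i\eta^j,\qquad R_a=-\iota R=\sum_{i,j}\Omega_{ij}a_j\eta^i .
\]
Let $\Y^r$ be the space of those $\Xi\in\A$ that are homogeneous of degrees $r+1$, $r+1$ and $r$ in $a$, $\theta$ and $\eta$ respectively, and satisfy $\iota\Xi=\sd\Xi=0$.

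\begin{definition}
We call $R$ \emph{$r$-elliptic} at a point if, for every nonzero covector $\xi=\sum\xi_i\theta^i$ at that point,
\[
\Xi\in\Y^r,\quad\xi\,\Xi=0,\quad R_a\Xi=0\qquad\Longrightarrow\qquad\Xi=0 .
\]
\end{definition}

We identify $TU$ with $U\times\R^n$ by means of the frame, with fiber coordinates $a_i$. Put
\[
Da_i=da_i+\sum_j\omega_{ij}a_j,\qquad\mu=Da_1\wedge\dots\wedge Da_n .
\]
Let $\theta^i$ act on differential forms by exterior multiplication, and $\eta^i$ by interior multiplication with $\partial/\partial a_i$. These operators anticommute. The map $\Xi\mapsto\Xi\mu$ identifies $\A$-valued functions or distributions on $U$ with forms on $TU$ whose coefficients are polynomials in $a$.

By \eqref{eq:cartan}, $d(Da_i)=\sum_j(\Omega_{ij}a_j-\omega_{ij}Da_j)$. Splitting $d$ according to the number of factors $\theta^i$ that it adds, we obtain
\begin{equation}\label{eq:split}
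d(\Xi\mu)=(\dv\Xi+\nabla\Xi+R_a\Xi)\mu,\qquad\dv=\sum_i\partial_{a_i}\partial_{\eta^i}.
\end{equation}
Here $\nabla$ is the covariant exterior derivative. It equals $\sum_i\theta^iX_i$ plus a term of order zero with smooth coefficients. It raises the degree in $\theta$ by one and preserves the degrees in $a$ and $\eta$. For a function $f(x,a)$,
\[
\nabla(f\Xi)=(\nabla f)\Xi+f\nabla\Xi,\qquad\nabla f=\sum_i\theta^iX_if-\sum_{i,j}\omega_{ij}a_j\partial_{a_i}f .
\]

The operator $I=\sum_i\theta^i\eta^i$ is the derivation on forms that replaces $Da_i$ by $\theta^i$. The commutator $dI-Id$ is again a derivation. It vanishes on $\theta^i$, it vanishes on $Da_i$ by the first equation in \eqref{eq:cartan}, and it maps a function $f$ to $-\sd f$. Hence
\begin{equation}\label{eq:dI}
(dI-Id)(\Xi\mu)=-(\sd\Xi)\mu .
\end{equation}

\subsection{The limit forms}
Consider the maps $E_\e=\sum_ja_je^\e_j$ and $E=\sum_ja_je_j$ from $TU$ to $\R^{n+1}$. Put
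\[
h_a=\sum_jh_ja_j,\qquad\tau_a=\sum_{i,j}\tau_{ij}a_j\eta^i,\qquad\Xi^r_\e=\frac1{r!}h_a\tau_a^r .
\]
By \eqref{eq:frame},
\[
dE_\e=h_a\nu_\e+\sum_i\Big(Da_i+\sum_j\tau_{ij}a_j\Big)e_i^\e .
\]
The pull-back of the volume form of $\R^{n+1}$ is therefore
\begin{equation}\label{eq:T}
T_\e:=E_\e^*\vol=h_a\wedge\bigwedge_i\Big(Da_i+\sum_j\tau_{ij}a_j\Big)=h_a\exp(\tau_a)\mu=\sum_{r=0}^{n-1}\Xi^r_\e\,\mu .
\end{equation}
All estimates below refer to the coefficients of such polynomials in $a$. Lemma \ref{lem:moll} gives
\begin{equation}\label{eq:size}
|\Xi^r_\e|\leq C|D^2y_\e|\,\e^{r(2\alpha-1)}\leq C\e^{(2r+1)\alpha-(r+1)} .
\end{equation}

\begin{proposition}\label{prop:limit}
Let $\alpha>1/2$. As $\e\to0$, the $\Xi^r_\e$ converge in $\CC^s$, for every $s<\alpha-1$, to distributions $\Xi^r\in\CC^{\alpha-1}$ with values in $\Y^r$. We have $\Xi^r=0$ if $\alpha>\alpha_r$. With $\Xi^{-1}=0$, the following equations hold for all $r\geq0$:
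\begin{align}
\dv\Xi^{r+1}+\nabla\Xi^r+R_a\Xi^{r-1}&=0,\label{eq:sys}\\
\dv(E\,\Xi^{r+1})+\nabla(E\,\Xi^r)+R_aE\,\Xi^{r-1}&=0.\label{eq:sysE}
\end{align}
The second equation is understood for each of the $n+1$ components of $E$.
\end{proposition}

\begin{proof}
Regard $E_\e(x,a)$ as a function of $(\e,x,a)$, and write the pull-back of $\vol$ under this map as $T_\e+d\e\wedge S_\e$. It is given by \eqref{eq:T}, with $h_j$ and $\tau_{ij}$ replaced by
\[
h_j+\langle\partial_\e e_j^\e,\nu_\e\rangle\,d\e\qquad\text{and}\qquad\tau_{ij}+\langle\partial_\e e^\e_j,e^\e_i\rangle\,d\e .
\]
By Lemma \ref{lem:moll}, $|T_\e|+|S_\e|\leq C\e^{\alpha-1}$. The pull-back is closed, so $\partial_\e T_\e=dS_\e$. For $\e<\delta$ it follows that
\[
T_\e=T_\delta-d\int_\e^\delta S_t\,dt,\qquad\int_0^\delta|S_t|\,dt\leq C\delta^\alpha .
\]
Thus $T_\e$ converges to a distributional form $T=\sum_r\Xi^r\mu$. For $\delta\leq\e$ we simply have $|T_\e|\leq C\delta^{\alpha-1}$. By (H2), the $T_\e$ and $T$ are bounded in $\CC^{\alpha-1}$, and (H1) gives the asserted convergence. The vanishing for $\alpha>\alpha_r$ follows from \eqref{eq:size}.

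The forms $T_\e$ and $E_\e T_\e$ are closed, being pull-backs of forms of top degree. By (H3), applied with some $\beta\in(1/2,\alpha)$, we have $E_\e T_\e\to ET$. Hence $dT=0$ and $d(ET)=0$. By \eqref{eq:split}, the parts of these equations of degree $r+2$ in $\theta$ are \eqref{eq:sys} and \eqref{eq:sysE}.

It remains to show that $\Xi^r$ takes values in $\Y^r$. Since $\tau_{ij}$ is skew, $\iota\tau_a=0$, and so $\iota\Xi^r=0$. Next, $dy_\e=\sum_i\theta^i_\e e^\e_i$ implies
\[
\frac{d}{dt}\Big|_{t=0}(E_\e+ty_\e)^*\vol=I_\e T_\e,\qquad I_\e=\sum_i\theta^i_\e\eta^i .
\]
So $I_\e T_\e$ is closed. By Lemma \ref{lem:moll}, $(I_\e-I)T_\e=O(\e^{2\alpha-1})$, and therefore $IT$ is closed. Since $T$ is closed as well, \eqref{eq:dI} yields $\sd\Xi^r=0$.
\end{proof}

\subsection{A regularity criterion}

\begin{proposition}\label{prop:reg}
Let $k\geq1$ and $\alpha>\alpha_k$. Suppose that $R$ is $r$-elliptic at every point of $U$ for $r=0,\dots,k-1$. Then every isometric immersion $y\in C^{1,\alpha}_\loc(U;\R^{n+1})$ is smooth.
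\end{proposition}

\begin{proof}
By Proposition \ref{prop:limit}, $\Xi^j=0$ for all $j\geq k$. We argue by downward induction. Let $0\leq r\leq k-1$, and suppose that $\Xi^j=0$ for all $j>r$. Equation \eqref{eq:sys}, with the indices $r+1$ and $r$, becomes
\begin{equation}\label{eq:top}
R_a\Xi^r=0,\qquad\nabla\Xi^r=-R_a\Xi^{r-1}.
\end{equation}

\emph{Step 1: $\Xi^r$ is H\"older continuous.} On $\Y^r$-valued distributions, consider the first order operator
\[
\mathcal P\Xi=\big(\nabla\Xi,\ \partial_1(R_a\Xi),\dots,\partial_n(R_a\Xi)\big).
\]
Its principal symbol is injective by $r$-ellipticity. By \eqref{eq:top}, $\mathcal P\Xi^r\in\CC^{\alpha-1}$. Lemma \ref{lem:ell}(i) gives $\Xi^r\in\CC^\alpha$.

\emph{Step 2: if $r\geq1$, then $\Xi^r=0$.} Both $E$ and $\Xi^r$ belong to $\CC^\alpha$, so the Leibniz rule applies to their product. Subtracting $E$ times \eqref{eq:sys} from \eqref{eq:sysE}, we get
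\[
(\nabla E)\,\Xi^r=0 .
\]
Recall that $E=\sum_ja_jX_jy$. Thus each component $w$ of $y$ satisfies an equation
\[
\sum_{p,q}A^{pq}\partial_p\partial_qw=f .
\]
Here $f$ is locally bounded, the $A^{pq}\in\CC^\alpha$ take values in a finite-dimensional subspace of $\A$, and the principal symbol at a covector $\xi$ is
\[
\Big(\sum_j\xi(X_j)a_j\Big)\,\xi\,\Xi^r .
\]

Suppose that $\Xi^r(x_0)\neq0$. By \eqref{eq:top} and $r$-ellipticity, $\xi\,\Xi^r(x_0)\neq0$ for every $\xi\neq0$. Multiplication by a nonzero linear polynomial in $a$ is injective. Hence the symbol does not vanish at $x_0$, and Lemma \ref{lem:ell}(ii) applies.

By \eqref{eq:comm}, the functions $\sum A^{pq}\partial_p\partial_q(w*\rho_\e)$ are bounded uniformly in $\e$. Therefore $D^2y_\e$ is bounded in $L^2(B)$ for a ball $B$ centered at $x_0$. Since $r\geq1$, the first inequality in \eqref{eq:size} shows that $\Xi^r_\e\to0$ in $L^2(B)$. As $\Xi^r$ is continuous, this contradicts $\Xi^r(x_0)\neq0$.

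\emph{Step 3: conclusion.} By induction we arrive at $r=0$. Now \eqref{eq:top} gives $\mathcal P\Xi^0=0$, so $\Xi^0$ is smooth by Lemma \ref{lem:ell}(i). This means that the forms $h_j$ converge in $\CC^s$, for $s<\alpha-1$, to smooth forms $\bar h_j$. Using (H3) and $\tau\to0$, we pass to the limit in \eqref{eq:frame}:
\[
de_j=\sum_i\omega_{ij}e_i+\bar h_j\nu,\qquad d\nu=-\sum_j\bar h_je_j .
\]
This is a linear system with smooth coefficients that expresses all first derivatives of the continuous functions $e_j$ and $\nu$. Hence these functions are smooth, and so is $y$.
\end{proof}

\subsection{Elliptic curvature tensors}
This subsection is linear algebra at a single point, and we allow bases that are not orthonormal. Given a basis, we write
\begin{equation}\label{eq:Rdec}
R=F+\eta^nP+\theta^nP'+\theta^n\eta^nJ,
\end{equation}
where $F,P,P',J$ do not contain $\theta^n$ or $\eta^n$. Thus $F$ is the restriction of $R$ to the hyperplane $H=\{a_n=0\}$. Let $\A_H$ be the subalgebra generated by the variables with index less than $n$. It has its own operators $\iota,\sd,\sd'$. We denote the degrees in the three groups of variables by $\deg_a$, $\deg_\theta$ and $\deg_\eta$, and we note that
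\begin{equation}\label{eq:euler}
\iota\sd'+\sd'\iota=\deg_a+\deg_\eta .
\end{equation}

\begin{lemma}\label{lem:red}
Suppose that $R$ is not $r$-elliptic. Then, in a suitable basis, there are nonzero $Z_0,W\in\A_H$, of degree $r$ in both $\theta$ and $\eta$, such that $Z_0$ is independent of $a$, $W$ is homogeneous in $a$, and
\begin{gather}
FZ_0=PZ_0=P'Z_0=0,\label{eq:Z}\\
\sd'W=0,\qquad FW=0,\qquad(\iota F)W=0.\label{eq:W}
\end{gather}
\end{lemma}

\begin{proof}
Let $\xi\neq0$ and $0\neq\Xi\in\Y^r$ satisfy $\xi\Xi=R_a\Xi=0$. By homogeneity, $\Xi$ is nonzero at some $a$ with $\xi(a)=1$. Choose the basis so that $\xi=\theta^n$ and this vector is $(0,\dots,0,1)$. Then $\Xi=\theta^n\tilde Z$, where $\tilde Z$ does not contain $\theta^n$. Let $Z\in\A_H$ be obtained from $\tilde Z$ by setting $a_n=1$ and $\eta^n=0$, and let $Z_0$ be its value at the origin. At $a=(0,\dots,0,1)$, the equation $\iota\Xi=0$ says that $\Xi$ does not contain $\eta^n$. Hence $Z_0\neq0$.

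Consider the even derivations $\bb=\sum\theta^i\partial_{\eta^i}$ and $\bb^*=\sum\eta^i\partial_{\theta^i}$. They are adjoint for the inner product in which the monomials are orthonormal, and $[\bb^*,\bb]=\deg_\eta-\deg_\theta$. So they have the same kernel on elements of equal degree in $\theta$ and $\eta$. The first Bianchi identity says that $\bb R=0$. Hence $\bb^*R=0$, and \eqref{eq:Rdec} gives $\bb^*P=-P'$.

Since $\bb=\iota\sd+\sd\iota$, we have $\bb\Xi=0$. The equations $\sd\Xi=\bb\Xi=0$ imply $\sd Z=\bb Z=0$ in $\A_H$. It follows that $\bb^*Z=0$ and $\sd'Z=[\bb^*,\sd]Z=0$. The equation $R_a\Xi=0$ implies
\begin{equation}\label{eq:PZ}
(P+\iota F)Z=0 .
\end{equation}
We apply $\sd'$ to \eqref{eq:PZ}. Since $\sd'\iota F=2F$ by \eqref{eq:euler}, we obtain $FZ=0$. At the origin, \eqref{eq:PZ} reads $PZ_0=0$, and applying $\bb^*$ gives $P'Z_0=0$. This proves \eqref{eq:Z}.

Finally, let $W$ be the homogeneous part of $Z$ of highest degree in $a$. The highest order parts of $\sd'Z=0$, $FZ=0$ and \eqref{eq:PZ} are the equations \eqref{eq:W}.
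\end{proof}

\begin{lemma}\label{lem:ann}
Let $Z\neq0$ be an element of degree $\ell$ in an exterior algebra. If $A_0,\dots,A_\ell$ are homogeneous elements with $A_iZ=0$ for all $i$, then $A_0\cdots A_\ell=0$.
\end{lemma}

\begin{proof}
We claim that every product of $s+1$ homogeneous annihilators of $Z$ annihilates $D_1\cdots D_sZ$, for all derivatives $D_1,\dots,D_s$ with respect to the generators. This is clear for $s=0$.

For the induction step, put $Z'=D_2\cdots D_sZ$. Apply $D_1$ to $A_1\cdots A_sZ'=0$ and multiply by $A_0$. Each term in which $D_1$ falls on some $A_i$ contains $Z'$ and $s$ undifferentiated annihilators, so it vanishes. What remains is $A_0\cdots A_sD_1Z'=0$, which proves the claim. For $s=\ell$ we can choose the $D_i$ so that $D_1\cdots D_\ell Z$ is a nonzero number.
\end{proof}

For a smooth hypersurface, Gauss' equation $\Omega_{ij}=h_i\wedge h_j$ reads $R=-\frac12q^2$, where $q=\sum q_{ij}\theta^i\eta^j$ is the second fundamental form. This explains the last condition in the next proposition.

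\begin{proposition}\label{prop:alg}
Each of the following conditions implies that $R$ is $r$-elliptic.
\begin{enumerate}[(i)]
\item $R^j\neq0$ for some $j\geq\max\{2,2r+1\}$.
\item $r=0$, $n\geq3$, and the sectional curvature is positive.
\item $r\geq1$, $n\geq2r+2$, and the restriction of $R$ to every subspace of dimension $2r+1$ equals $-\frac12q^2$ for some positive definite symmetric form $q$ on that subspace.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $R$ is not $r$-elliptic, and let $Z_0$ and $W$ be as in Lemma \ref{lem:red}.

(i) By \eqref{eq:Rdec}, $R^j$ is a sum of multiples of $F^{j-1}$ and $PP'F^{j-2}$. The latter is a product of $j\geq2r+1$ annihilators of $Z_0$, so it vanishes by Lemma \ref{lem:ann}.

It remains to show that $F^{j-1}=0$. If $r=0$, then $Z_0$ is a nonzero number and $F=0$. If $r\geq1$, we apply $\iota$ to $FW=0$ and use \eqref{eq:W} to get $F\,\iota W=0$. By \eqref{eq:euler},
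\[
\sd'\iota W=(\deg_aW+r)W\neq0 .
\]
So, at a suitable value of $a$, $\iota W$ is a nonzero element of degree $2r-1$ that is annihilated by $F$. Lemma \ref{lem:ann} gives $F^{2r}=0$, and $j-1\geq2r$. In both cases $R^j=0$, a contradiction.

(ii) As before $F=0$. This is impossible because $H$ contains a two-plane.

(iii) The form $W$ is nonzero for some choice of $a\in H$ and of $2r$ vectors in $H$ as its arguments. These lie in a subspace of $H$ of dimension $m=2r+1$. We restrict everything to this subspace; then $W\neq0$ and \eqref{eq:W} still holds. In a suitable basis we have $q=\sum_{i=1}^m\theta^i\eta^i$. With $\lambda=\sum a_i\theta^i$, the equations \eqref{eq:W} become
\[
\sd'W=0,\qquad q^2W=0,\qquad\lambda qW=0 .
\]

Put $\Lambda=\sum\partial_{\eta^i}\partial_{\theta^i}$ and $\sd^*=\sum\partial_{\theta^i}\partial_{a_i}$. Direct computation gives
\begin{gather*}
[\Lambda,q]=m-\deg_\theta-\deg_\eta,\qquad[\Lambda,\sd']=-\sd^*,\qquad[\sd^*,q]=\sd',\\
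\sd^*\lambda+\lambda\sd^*=m-\deg_\theta+\deg_a .
\end{gather*}
By the first relation, $q$ and $\Lambda$ are the raising and lowering operators of a representation of $\mathfrak{sl}_2$, in which $W$ has weight $2r-m=-1$. In a finite-dimensional representation, $q$ is injective on vectors of weight $-1$. Moreover, such a vector is annihilated by $q^2$ only if it lies in a sum of two-dimensional irreducible representations, and then it is annihilated by $\Lambda$. Hence $qW\neq0$ and $\Lambda W=0$.

The second relation now gives $\sd^*W=0$, and the third gives $\sd^*(qW)=0$. By the fourth,
\[
0=\sd^*(\lambda qW)=\big(m-(r+1)+\deg_aW\big)qW=(r+\deg_aW)\,qW .
\]
Since $r\geq1$, this is a contradiction.
\end{proof}

\subsection{Jacobians with almost exact minors}
The next estimate involves only one factor $|du|$, whatever the dimension.

\begin{proposition}\label{prop:jac}
Let $n=2p$, let $V\subset\R^n$ be open, and let $u\in C^\infty(V;\R^n)$. Let $\gamma_{ij}=-\gamma_{ji}$ be smooth one-forms on $V$, and put $G_{ij}=du_i\wedge du_j-d\gamma_{ij}$. If $\phi\in C_c^\infty(\R^n)$ and $u^{-1}(\supp\phi)$ is compact, then
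\[
\Big|\int_V\phi(u)\big(du_1\wedge\dots\wedge du_n-\Pf(G)\big)\Big|\leq C(n,\phi)\int_V|\gamma|\,(1+|du|)\,(1+|\gamma|+|G|)^n\,dx .
\]
\end{proposition}

\begin{proof}
We use $\A$-valued functions on $V$, with $\theta^i=dx_i$. The exterior derivative $d$ acts in $x$ only and anticommutes with $\iota$. Define
\begin{gather*}
v=\sum_idu_i\,\eta^i,\qquad\Gamma=-\frac12\sum_{i,j}\gamma_{ij}\eta^i\eta^j,\qquad f=-\frac12\sum_{i,j}G_{ij}\eta^i\eta^j,\\
s=f-\frac{v^2}2=-d\Gamma,\qquad t=\iota\Gamma,\qquad\kappa=\iota v=-d(a\cdot u).
\end{gather*}
The elements $v,t,s,f$ are even, while $\Gamma$ and $\kappa$ are odd. We have $dv=ds=0$, $dt=\iota s$ and $\iota t=0$.

Let $Q(v,t,s)$ be a polynomial that is homogeneous of degree $n$ when $v,t,s$ have the weights $1,1,2$. Subscripts denote partial derivatives. The product $\Gamma Q_t$ has degree $n+1$ in $\eta$, so it vanishes. Hence
\begin{align*}
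0=\iota(\Gamma Q_t)&=tQ_t-\Gamma\kappa Q_{tv}-\Gamma(\iota s)Q_{ts},\\
(d+\kappa)(\Gamma Q_s)&=-sQ_s-\Gamma\kappa Q_s-\Gamma(\iota s)Q_{ts}.
\end{align*}
With $\mathcal E=t\partial_t+s\partial_s$ and $\mathcal L=\partial_s-\partial_t\partial_v$, subtraction gives
\begin{equation}\label{eq:Q}
-(d+\kappa)(\Gamma Q_s)=\mathcal EQ+\Gamma\kappa\,\mathcal LQ .
\end{equation}

To choose $Q$, we treat $v,t,s$ as indeterminates and put $f=s+v^2/2$. Let $\Phi(t,f)=\sum_{j=0}^pc_jt^{2j}f^{p-j}$, where
\[
c_0=-1,\qquad(p-j)c_j=(2j+1)(2j+2)(2p+2j+1)c_{j+1}.
\]
The recursion says that $\Phi_f=(2t\partial_t+2f\partial_f+3)\Phi_{tt}$. The polynomial
\[
N=(v^2/2)^p+\Phi+v\Phi_t
\]
vanishes for $t=s=0$. So $N=\mathcal EQ$ for a polynomial $Q$ of the required homogeneity. We compute
\[
(\mathcal E+1)\mathcal LQ=\mathcal LN=\Phi_f-\Phi_{tt}-v^2\Phi_{ttf}=(\mathcal E+1)(2\Phi_{tt}).
\]
Since $\mathcal E+1$ is injective on polynomials, $\mathcal LQ=2\Phi_{tt}$. Thus \eqref{eq:Q} becomes
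\begin{equation}\label{eq:key}
(v^2/2)^p-f^p=-(d+\kappa)(\Gamma Q_s)-\big[(\Phi+f^p)+v\Phi_t+2\Gamma\kappa\Phi_{tt}\big].
\end{equation}
The coefficient of $\eta^1\cdots\eta^n$ on the left is $(-\frac12)^pn!\,\big(du_1\wedge\dots\wedge du_n-\Pf(G)\big)$. Every term in the square bracket contains at least one factor $\gamma$ and at most one factor $du$. Its remaining factors, at most $n$ in number, are $\gamma$ or $G$.

The identity \eqref{eq:key} is polynomial in $a$. Multiply it by $e^{-a\cdot u}$, which turns the first term on the right into $-d(e^{-a\cdot u}\Gamma Q_s)$. Then put $a=-i\zeta$ and integrate against $(2\pi)^{-n}\hat\phi(\zeta)\,d\zeta$. This replaces $e^{-a\cdot u}$ by $\phi(u)$, and its product with a monomial in $a$ by a derivative of $\phi$ at $u$, up to sign. The exact term now has compact support, so integration over $V$ proves the estimate.
\end{proof}

\section{Proof of Theorems \ref{thm:degree}, \ref{thm:pf} and \ref{thm:convex}}\label{sec:proofs}

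\begin{proof}[Proof of Theorem \ref{thm:degree}]
Both sides of the identity define Radon measures on $S^n\setminus\nu(\partial U)$. So we may assume that $\varphi$ is smooth and supported in a small open cap $D$ whose closure does not meet $\nu(\partial U)$. We use coordinates $z_0,\dots,z_n$ on $\R^{n+1}$, and after a rotation we may assume that $\overline D\subset\{z_0>0\}$. On this hemisphere the volume form is $z_0^{-1}dz_1\wedge\dots\wedge dz_n$. Define $\phi\in C_c^\infty(\R^n)$ by $\phi(z_1,\dots,z_n)=\varphi(z)/z_0$, extended by zero outside the unit ball.

The set $V=\nu^{-1}(D)$ is relatively compact in $U$, and $\nu(\partial V)\subset\partial D$. For small $\e$, the set $\nu_\e(\overline V)$ lies in the hemisphere, $\nu_\e(\partial V)$ does not meet $\supp\varphi$, and $\deg(\nu_\e,V,\cdot)=\deg(\nu,U,\cdot)$ on $\supp\varphi$. Let $u_i$ be the $z_i$-component of $\nu_\e$, for $i=1,\dots,n$. The degree formula for smooth maps gives
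\begin{equation}\label{eq:smoothdeg}
\int_{S^n}\varphi\deg(\nu,U,\cdot)\,d\HH^n=\int_V\phi(u)\,du_1\wedge\dots\wedge du_n .
\end{equation}

Let $O_{il}$ be the $z_i$-component of $e^\e_l$, for $1\leq i,l\leq n$, and put $\gamma_{ij}=\sum_{l,m}O_{il}O_{jm}\tau_{lm}$. By \eqref{eq:frame} and Gauss' equation for $y_\e$,
\[
du_i\wedge du_j=\sum_{l,m}O_{il}O_{jm}\,h_l\wedge h_m,\qquad h_l\wedge h_m=\Omega_{lm}+d\tau_{lm}+O(|\tau|).
\]
Since $|dO|\leq C\e^{\alpha-1}$ and $|\tau|\leq C\e^{2\alpha-1}$, it follows that
\[
G_{ij}=du_i\wedge du_j-d\gamma_{ij}=\sum_{l,m}O_{il}O_{jm}\Omega_{lm}+O(\e^{3\alpha-2}).
\]
In particular $G$ is bounded. The matrix $(\nu_\e,e^\e_1,\dots,e^\e_n)$ belongs to $SO(n+1)$, so $\det O$ is the $z_0$-component of $\nu_\e$. Therefore
\[
\phi(u)\Pf(G)\to\varphi(\nu)\Pf(\Omega)\quad\text{uniformly on }V .
\]
By Proposition \ref{prop:jac}, the right hand side of \eqref{eq:smoothdeg} differs from $\int_V\phi(u)\Pf(G)$ by $O(\e^{3\alpha-2})$. Letting $\e\to0$ completes the proof.
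\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pf}]
The element $R^{n/2}$ is a nonzero constant multiple of $K\,\theta^1\cdots\theta^n\eta^1\cdots\eta^n$, so it vanishes nowhere. We have $n/2\geq2$, and for $r\leq k-1$ we have $2r+1\leq2k-1\leq n/2$. By Proposition \ref{prop:alg}(i), $R$ is $r$-elliptic for $r=0,\dots,k-1$. Proposition \ref{prop:reg} shows that $y$ is smooth.

Consequently $K$ is the Jacobian of $\nu$. For disjoint closed sets $E_i$, the area formula gives
\[
\sum_i\HH^n(\nu(E_i))\leq\sum_i\int_{E_i}|K|\,d\vol_g\leq\int_M|K|\,d\vol_g .
\]
Since $K\neq0$, the second fundamental form has rank $n\geq4$ everywhere. The remaining assertions follow from the two theorems in Section \ref{sec:classical}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:convex}]
In both cases the sectional curvature is positive, so $R$ is $0$-elliptic by Proposition \ref{prop:alg}(ii). For $n=3$ we can thus apply Proposition \ref{prop:reg} with $k=1$. Let $n\geq4$.

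In case (i), $R=-\frac12q^2$ with $q$ positive definite. By Proposition \ref{prop:alg}(iii), $R$ is $r$-elliptic for $1\leq r\leq\lfloor n/2\rfloor-1$. So Proposition \ref{prop:reg} applies with $k=\lfloor n/2\rfloor$.

In case (ii), consider a three-dimensional subspace of a tangent space. It has an orthonormal basis in which the restricted curvature operator is diagonal, with positive eigenvalues $K_{12},K_{13},K_{23}$. There are positive numbers $q_1,q_2,q_3$ with $K_{ij}=q_iq_j$. Hence the restriction of $R$ is $-\frac12q^2$ with $q=\sum q_i\theta^i\eta^i$. By Proposition \ref{prop:alg}(iii), $R$ is $1$-elliptic, and Proposition \ref{prop:reg} applies with $k=2$.

Thus $y$ is smooth in all cases. Its second fundamental form has rank $n\geq3$ because the sectional curvature is positive. Uniqueness follows from the Beez--Killing theorem.
\end{proof}

\end{document}
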